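# Latin transversals of Latin cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2006 Z.-W. Sun conjectured that every $n\times n\times n$ Latin cube contains a Latin transversal. We prove this for all sufficiently large $n$, odd or even. Absorption and rainbow matchings reduce the problem to cubes close to the addition cube of a cyclic group. These are handled by an identity which writes the set of all coordinates and symbols as a signed sum of cells.

## 1. Introduction

A *Latin cube* of order $n$ is an $n\times n\times n$ array on $n$ symbols in which no line repeats a symbol. A *Latin transversal* consists of $n$ cells, any two of which differ in all three coordinates and in their symbols. Sun [S] showed by the polynomial method that each subcube of the addition cube of $\mathbb Z/N\mathbb Z$ has one, and he posed the following conjecture.

**Sun's Conjecture.** *Every Latin cube has a Latin transversal.*

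(The wording in [S] only forbids two cells in one line. We use the stronger notion, which is what Sun obtains for cyclic groups and is how the conjecture is understood; see [PPTV].)

This is the three-dimensional companion of Ryser's conjecture on Latin squares of odd order. Both belong to Wanless' conjecture [W] that every Latin hypercube of odd order or odd dimension has a transversal. Sun's conjecture is known for $n\le6$ (see [MW], [W]) and for special classes of cubes, such as the completely reducible ones [T]. Wanless' conjecture is known for $n\le5$ (see [T], [PPV]). For large Latin squares, Montgomery [M2] obtained partial transversals with $n-1$ cells. We establish the following theorem.

**Theorem 1.1.** *There is an integer $n_0$ such that every Latin cube of order $n\ge n_0$ has a Latin transversal. In other words, if $|X|=n\ge n_0$ and $L:X^3\to X$ is bijective in each variable, then there are numberings $\{a_i\}_{i=1}^n$, $\{b_i\}_{i=1}^n$, $\{c_i\}_{i=1}^n$ of $X$ for which the values $L(a_i,b_i,c_i)$ are distinct.*

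*Remark* 1.1. Our proof gives no explicit $n_0$, and it leaves finitely many orders open.

**Example 1.1.** Let $n$ be even. Modify the addition cube of $\mathbb Z/n\mathbb Z$ by adding $2$ in each cell whose three coordinates are even. Summing the symbols shows that a Latin transversal has either $0$ or $n/2$ modified cells. These are the two extreme values, and a random diagonal has about $n/8$. So we cannot in general find a transversal by repairing a typical partial one.

We regard the cube as a hypergraph $H$ on $V=V_1\cup\dots\cup V_4$, where $|V_i|=n$ and any three vertices from different parts lie in exactly one edge. We seek a perfect matching. For a pair $p$ of vertices from two parts, the *link* $\ell(p)=\{q:p\cup q\in H\}$ is a perfect matching between the other two parts. Hence every edge $p\cup q$ gives an identity in $\mathbb Z^V$:
$$\sum_{v\in V}v=\sum_{q'\in\ell(p)}(p+q')+\sum_{p'\in\ell(q)}(p'+q)-n(p+q).\tag{1.1}$$
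The main new point is to apply Markov's inequality to (1.1). Our absorbers follow the philosophy of [M2] and of the zero-sum absorption of Müyesser and Pokrovskiy [MP].

Now we introduce some notation. We assume throughout that Theorem 1.1 fails, and take an ultraproduct of counterexamples. Thus $n$ is an infinite hyperinteger and **$H$ has no perfect matching**. The symbols $O(1)$, $o(1)$ and $\Omega(1)$ mean finite, infinitesimal, and positive but not infinitesimal. We write $\approx$ for equality up to $o(1)$, and $C$ for finite constants. Objects are internal unless defined through standard parts, and "a.e." refers to uniform Loeb measure.

A set $U\subseteq V$ is *large* if $|V\setminus U|=o(n)$, and *balanced* if it meets the parts equally. We often identify $U$ with $H[U]$. For a function $F$ on vertices we put $F(U)=\sum_{v\in U}F(v)$, and $F(M)=F(V(M))$ for a matching $M$. Throughout, $c=10^{-7}$.

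Section 2 contains some lemmas, and Section 3 an absorption theorem. In Sections 4 and 5 we reduce the problem to nearly cyclic cubes. Section 6 gives a criterion for perfect matchings, and in Section 7 we prove Theorem 1.1.

## 2. Some lemmas

We need three known results.

**Theorem A** (Haxell [H]). *Let $\mathcal F_i$ $(i\in I)$ be families of sets of size at most $3$. Suppose that, for each nonempty $J\subseteq I$, no set of at most $5(|J|-1)$ points meets all members of $\bigcup_{i\in J}\mathcal F_i$. Then the families have pairwise disjoint representatives.*

Taking a maximal $J$ whose members are all met by a set $T$ of at most $6|J|$ points, we obtain the following for arbitrary families.

(2.1) There is a set $T$ with $|T|\le6|I|$ such that the families having a member disjoint from $T$ have disjoint representatives avoiding $T$.

**Theorem B** (Montgomery [M1, Lemma 10.7]). *For every sufficiently large $h$ there is a bipartite graph of maximum degree at most $100$, with classes $X$ and $Y\cup Y'$ where $|X|=3h$ and $|Y|=|Y'|=2h$, in which $X$ can be matched onto $Y\cup Y''$ for every $h$-subset $Y''$ of $Y'$.*

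**Theorem C** (Ehard, Glock and Joos [EGJ, Theorem 1.2]). *Let $0<\delta<1$, $\varepsilon=\delta/800$, and let $D$ be sufficiently large. Consider a $4$-graph with degrees at most $D$, codegrees at most $D^{1-\delta}$ and at most $\exp(D^{\varepsilon^2})$ edges. Take at most $\exp(D^{\varepsilon^2})$ nonnegative edge functions $g$ with $\sum g\ge D^{1+\delta}\max g$. Then some matching has $g$-weight $(1\pm D^{-\varepsilon})\sum g/D$ for every $g$.*

Let $\mathbb T=\mathbb R/\mathbb Z$. A *labeling* maps vertices to $\mathbb T^d\times A$, where $A$ is a (hyper)finite abelian group. We use the maximum norm, nonzero elements of $A$ having norm $1$. The *noise* of a labeling $F$ on a subgraph is $\max_e\|F(e)\|$, and $F$ is *exact* if this is zero. Its *energy* is the least total of a function $a\ge0$ on the vertices with $\|F(e)\|\le a(e)$ for all $e$.

Choose a matching $N$ greedily in decreasing order of $\|F(e)\|$, and give each vertex of $e\in N$ the weight $\|F(e)\|$. These *greedy weights* show that the energy is at most $4\sum_{e\in N}\|F(e)\|$.

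For a $\mathbb T$-valued labeling $\theta$ we also regard $\theta(e)$ as a real number in $(-\frac12,\frac12]$. For an edge weighting $\omega$ we put $\theta(\omega)=\sum\omega(e)\theta(e)$. We call $\theta$ *biased* if $|\sum_{x\in V_1}e^{2\pi i\theta(x)}|\ge(\frac12-o(1))n$, the sum being over its domain. A nonempty subgraph is *$\varepsilon$-dense* if its minimum degree is at least $(1-\varepsilon)n^2$, and *dense* if this holds with $\varepsilon=10^{-3}$.

**Lemma 2.1.** *Let $K$ be dense, and let $b:V(K)\to\mathbb R$ have equal sums on the four parts. Then there is a unique $\psi$ with equal sums on the parts such that $\sum_{v\in e\in K}\psi(e)=n^2b(v)$ for all $v$. Moreover $\|\psi\|\le3\|b\|$, both in $\ell^1$ and in $\ell^\infty$.*

*Proof.* If the sums of $\psi$ equal $nm$, then the left side divided by $n^2$ is $\psi+3m$, up to an operator of norm at most $0.004$. Also $\|\psi\|\le2\|\psi+3m\|$. This gives the bound, hence injectivity, hence surjectivity. ∎

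Adding $n^{-2}\psi(e)$ to an edge weighting changes its degrees by $b$. Also, let $\theta$ have noise at most $\eta\le10^{-5}$ and energy $E$ on $K$. We can subtract a real function $\psi$ with $\|\psi\|_\infty\le3\eta$ and $\|\psi\|_1\le12E$ to make $\theta$ *centered*, meaning that $\sum_{v\in e\in K}\theta(e)=0$ for all $v$. We call $\theta$ *flat* on $K$ if its centered version is exact. Equivalently, $\theta(e)=\psi(e)$ in $\mathbb R$ for some real $\psi$.

**Lemma 2.2.** *Let $F$ have noise at most $\eta\le10^{-5}$ on an $\varepsilon$-dense $K$, where $\varepsilon\le10^{-3}$. Put $D=\{F(x)-F(x'):x,x'\in V_1\cap V(K)\}$.*

(i) *For $v,v'\in V(K)$ in the same part, and each $j$, there is an injection $\iota$ into $V_j$, defined on all but $2\varepsilon n$ vertices of $V_j$, with $\|F(\iota u)-F(u)-F(v)+F(v')\|\le4\eta$.*

(ii) *$D+D$ lies within $8\eta$ of $D$, and $D$ has at most $n/(1-2\varepsilon)$ elements at mutual distances exceeding $8\eta$.*

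(iii) *If $F$ is $\mathbb T$-valued and biased, then it is flat. If it is also centered, then it is constant on each part.*

*Proof.* (i) If $v\notin V_j$, choose $z$ in a third part so that $\ell(vz)$ and $\ell(v'z)$ together give at most $2\varepsilon n$ edges outside $K$. Follow one link and return along the other; the error is at most $2\eta$. If $v\in V_j$, first replace $v,v'$ in this way by two vertices of another part.

(ii) Compose two injections, and count the pairs $(u,\iota u)$, respectively.

(iii) By (i), all elements of $D$ have norm at most $1/10$. Doubling a largest one shows that they have norm at most $8\eta$. So $F$ is within $12\eta$ of a constant on each part, and hence is flat. The last assertion follows from Lemma 2.1. ∎

For a large set $U$, take $\mathbb Z^U$ modulo the edges inside $U$. Let $A(U)$ be the subgroup generated by differences of vertices in the same part. Subtracting the vertices of a fixed edge gives an exact labeling $f:U\to A(U)$. Every exact labeling of $U$ is a homomorphic image of $f$, up to constants on the parts whose sum is zero. The proof of Lemma 2.2 with $\eta=0$, averaged over $D=A(U)$, gives
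$$|A(U)|\le(1+o(1))n,\qquad\sum_{g\in A(U)}\Big||V_j\cap f^{-1}(g)|-\frac n{|A(U)|}\Big|=o(n).\tag{2.2}$$
It also shows that $A(U')\to A(U)$ is onto for every large $U'\subseteq U$.

**Lemma 2.3.** *In Lemma 2.2 let $F=(\theta,f)$ take values in $\mathbb T\times A$, where the differences of $f$ generate $A$. If $\theta$ is not flat, then $D$ is $C\eta$-dense in $\mathbb T\times A$, and $|A|\le Cn\eta$.*

*Proof.* If some element of $D$ has norm in $[16\eta,1000\eta]$, add it repeatedly, using Lemma 2.2(ii). This takes us around each circle in steps of length at most $C\eta$, which gives both assertions.

Otherwise any two elements of $D$ within $990\eta$ are within $24\eta$. The resulting classes form a group, and a choice of representatives is a homomorphism up to $32\eta$. Averaging the real error cocycle gives a true homomorphism within $32\eta$ of this choice. Its image is $900\eta$-separated. Round the differences from a fixed edge to this image, moving each by at most $60\eta$. The rounded labeling is exact, so $\theta$ is flat. ∎

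The next lemma is the argument behind Drisko's theorem [D]. For a balanced bipartite graph, let $D_1$ and $D_2$ consist of the vertices, in the two classes, that are missed by some maximum matching. As is well known, $|D_i|-|N(D_i)|$ is the deficiency, and the two sets $D_i\cup N(D_i)$ are disjoint.

**Lemma 2.4.** *Let $G_0$ be a balanced bipartite graph and $T$ a set of its vertices. For each color $q$ let $E_q$ be a set of possible edges inside $T$. We can add at most $2|T|$ edges of distinct colors so that, in the resulting graph $G$, no edge of an unused color joins $D_i$ to a vertex outside $N(D_i)$. In particular, $G$ has a perfect matching if $G_0\cup E_q$ has one for an unused $q$.*

*Proof.* First add at most $|T|/2$ edges of distinct colors so as to maximize the matching number. Then add offending edges one at a time. The matching number stays fixed, and each step enlarges some $N(D_i)\cap T$. ∎

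## 3. An absorption theorem

A fractional perfect matching is *admissible* if it equals $\omega_0+t1_N$, where $0\le\omega_0=O(n^{-2})$, $0\le t\le\frac12$, and $N$ is a matching.

**Theorem 3.1.** *Let $V'$ be large. There are an $o(1)$-dense $K\subseteq H[V']$, a labeling $\Theta=(\theta_1,\dots,\theta_d):V'\to\mathbb T^d$ with $d\le\log^3n$, and a function $a\ge0$ with the following properties.*

(i) *$\|\Theta(e)\|\le a(e)$ on $V'$, and $a(V')\le n^{3c}$.*

(ii) *On $K$, the labeling $\Theta$ is centered and has noise $O(n^{c-1})$. Each other vertex of $V'$ lies, with three vertices of $K$, in an edge $e$ with $\Theta(e)=0$.*

(iii) *Given $b:V\to[0,\infty)$, there are a matching $M_0$ in $V'$ and a balanced set $R_0\subseteq V(K)\setminus V(M_0)$ with*
$$|M_0|\le n^{1-c/2},\qquad|R_0|\le n^{1-3c/2},\qquad b(M_0)+b(R_0)=o(b(V)),$$
*such that the following holds. Let $M\supseteq M_0$ be a matching avoiding $R_0$, with $V''=V\setminus(V(M)\cup R_0)$ large and contained in $\{v\in V':a(v)\le n^{-0.1}\}$. If $\Theta(V''\cup R_0)=\Theta(\omega)$ for an admissible fractional perfect matching $\omega$ of $V''$, then $H$ has a perfect matching.*

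*Remark* 3.1. Suppose that an integer combination of the $\theta_i$, with coefficients at most $n^{0.7}$, differs from an exact labeling of $V'$ by a biased labeling. Then it is itself exact on $V'$, by (ii) and Lemma 2.2(iii).

*Remark* 3.2. If $V'$ is the complement of a matching, $\Theta$ is exact and $\Theta(V')=0$, then (iii) applies. Indeed, we cover the vertices of large $a$-weight greedily and obtain $\omega$ from Lemma 2.1.

An *absorber* for $Z$ is a set $B$, disjoint from $Z$, such that both $B$ and $B\cup Z$ have perfect matchings. Call $Z\subseteq V'$ *absorbable* if it has an absorber in $V'$, of size at most $\log^7n$, avoiding any prescribed $n^{1-c/4}$ vertices. A *$v$-triple* is a triple forming an edge with $v$.

**Lemma 3.1.** *Choose a random edge $e$ and, independently for each $v\in e$, a random $v$-triple $T_v$. With probability $1-o(1)$ these triples are disjoint and their union $Z$ is absorbable.*

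*Proof.* Write $e=xyzw$, $T_x=y_1z_1w_1$ and $T_y=x_2z_2w_2$. These six vertices are independent and uniform. Extend them at random to edges
$$E_1=x_3y_1z_2w_3,\qquad E_2=x_2y_4z_4w_1,\qquad E_3=x_5y_5z_1w_2,$$
and complete $N_1=x_3y_5z_4w'$ and $N_2=x_5y_4z'w_3$ to edges. With $q=z'w'$ we have
$$E_1+E_2+E_3-N_1-N_2=T_x+T_y-q.\tag{3.1}$$
In the same way $T_z+T_w$ yields a pair $p\in V_1\times V_2$.

Each new vertex is uniform given $Z$, and all vertices are distinct with probability $1-O(1/n)$. The edges $N_1,N_2$ are independent and uniform. It follows that $q$ is uniform, and that each vertex of the configuration outside $q$ is uniform given $q$. The same holds for $p$. The vertices outside $p\cup q$ form an absorber for $p\cup q$: use either $e$ and the six $E$'s, or the four edges $v\cup T_v$ and the four $N$'s.

View the configurations as edges $pq$ of a $D$-regular bipartite multigraph. Delete those which repeat a vertex or leave $V'$. Then, while some set $S$ comprising at most half of a component has fewer than $D|S|/\log^2n$ outgoing edges, delete these edges. In total a proportion $o(1)$ is deleted. Replace the deleted edges by loops. By Cheeger's inequality, after $t=\log^6n$ steps the lazy walk is pointwise within a factor $1+o(1)$ of uniform on its component.

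For a surviving edge $pq$, take a random walk of length $3t$ from $p$, conditioned to end at $q$. Up to a factor $2$, its first $2t$ steps, its last $2t$ steps, and the pair formed by its outer thirds are distributed as unconditioned walks from the ends. So with probability $1-o(1)$ its configurations avoid any prescribed $2n^{1-c/4}$ vertices outside $p\cup q$, and are disjoint except for consecutive end pairs. They form a path of odd length, whose alternating matchings give an absorber for $p\cup q$.

For a.e. $Z$, the edge $pq$ survives with conditional probability at least $\frac12$. We may thus choose the new vertices outside the prescribed set, and combine (3.1) and its analogue with an absorber for $p\cup q$. ∎

Fix an $o(1)$-dense $K\subseteq H[V']$ such that the conclusion of Lemma 3.1 holds conditionally on each $e\in K$.

**Lemma 3.2.** *Let $R\subseteq V(K)$, and let $\mathcal E$ be a multiset of edges of $K$, with $|R|+|\mathcal E|\le n^{1-c}\log^Cn$. Outside $R$ and any prescribed $n^{1-c/4}/2$ vertices, there is a set of size $n^{1-c}\log^{O(1)}n$ which is an absorber for every $L\subseteq R$ of the form $1_L=\sum_{e\in\mathcal E}\epsilon_ee$ with $\epsilon_e\in\{0,\pm1\}$.*

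*Proof.* For each $v\in V(K)$ fix an edge of $K$ through $v$. Call a $v$-triple *useful* if it is absorbable together with a proportion $1-o(1)$ of the choices of triples for the other three vertices of this edge. Almost all $v$-triples are useful. All the choices below can therefore be made greedily and disjointly.

Choose a useful triple $T_v$ for each $v\in R$. For each $e\in\mathcal E$ choose two quadruples of useful triples as in Lemma 3.1, each with its own absorber. Initially the $T_v$ and the triples in the first quadruples are declared *free*.

For each $v$ that occurs, we build a set which has a perfect matching together with any collection of the chosen $v$-triples that is as numerous as the initially free ones. Use Theorem B. Let $Y'$ consist of the chosen $v$-triples and some new useful ones, and let $Y$ consist of new useful ones. Include permanently all of $Y$, and enough new members of $Y'$ to bring the number of free ones to $h$. Represent each element of $X$ by a $9$-set that is absorbable with each of its neighbors, and add an absorber for each adjacency.

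Given $L$, use the edges $v\cup T_v$ for $v\in L$. Free both quadruples of $e$ if $\epsilon_e=1$, and neither if $\epsilon_e=-1$. Give each non-free quadruple to its absorber. The number of free $v$-triples is unchanged for every $v$. ∎

*Proof of Theorem 3.1.*

*Step 1: coordinates.* There are $O(\log n)$ vertices such that each $v\in V(K)$ differs from an integer combination $g(v)$ of them by a signed sum of $O(\log n)$ edges of $K$. To see this, start with one vertex of $V_1$. If $S\subseteq V_1\cap V(K)$ and $|S|\le n/10$, the links of two random pairs in $V_3\times V_4$ join $S$ in $K$ to at least $1.5|S|$ vertices of $V_2$ on average. Alternate between $V_1$ and $V_2$. Once $n/10$ vertices are reached, $O(\log n)$ further links reach all the others. Treat $V_3,V_4$ likewise.

Reduce $g$ modulo $n^2$. It then takes values in a group $G$ with $\log_2|G|\le\log^3n$.

*Step 2: switches.* For each $v\in V'\setminus V(K)$ fix five $v$-triples in $V(K)$, all these triples being disjoint. Let $g_i$ be the extension of $g$ that vanishes on the edges given by the $i$th system of triples.

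If an edge $e\subseteq V'$ avoids the triples of the $i$th system, we can cover its vertices outside $V(K)$ either by $e$ or by their $i$th edges. Call this choice a *switch*. It changes the $g$-sum of the covered vertices of $K$ by its *gain* $g_i(e)$.

Call a character $\theta:G\to\mathbb T$ *wild* if one of the following holds.

- $\|j\theta g(e)\|\ge\frac1{10}$ for some $e\in K$ and $j\le n^{1-c}$.
- There is a family $N_\theta$ of disjoint switches for which the sum of $\|\theta(\text{gain})\|$ lies in $[n^{2c},n^{2c}+1]$.

Otherwise call $\theta$ *tame*. For tame $\theta$, the labeling $\theta g_1$ has noise at most $n^{c-1}$ on $K$. It has energy $O(n^{2c})$ on $V'$. Indeed, every edge avoids one of the five systems, and $\sum_v\|\theta g_i(v)-\theta g_1(v)\|<n^{2c}$, as we see by using the edges of the first system as switches for the $i$th.

Take a maximal dissociated set of tame characters, so that each tame character is a combination of them with coefficients $0,\pm1$. Compose them with $g_1$, center on $K$, and extend again by the first system. This gives $\Theta$ satisfying (i) and (ii). We may assume that $a\ge1/n$.

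*Step 3: a Bohr set of gains.* A *bundle* is a set of disjoint switches, operated together, with the following properties. It has $O(n^{1-2c})$ vertices, of $b$-weight $O(n^{-2c}b(V))$. For each $\theta$, it meets switches of $N_\theta$ of total norm at most $n^c$.

Suppose that polylogarithmically many bundles have been chosen. Call *available* the elements $jg(e)$ as above, and the gains of bundles disjoint from those chosen. Every wild $\theta$ has norm at least $\frac1{10}$ on an available element. For the second kind, select each untouched switch of $N_\theta$ with probability $100n^{-2c}$. By the inequalities of Markov and Chernoff this can give a bundle of total norm at least $1$, and a suitable part of it will do.

We next use Bogolyubov's argument (see [TV]). Let $u_1,\dots,u_k$ be a maximal dissociated set of available elements, and put $t=\log^{10}n$. The probability measure with Fourier transform $\prod_i\cos^{2t}(\pi\theta(u_i))$ has transform below $1/|G|$ at wild characters. By Fourier inversion it is positive on
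$$\mathcal B=\{u:\|\theta(u)\|\le\tfrac1{10}\text{ for all tame }\theta\}.$$
So each element of $\mathcal B$ is a signed sum of at most $\log^{13}n$ available elements.

Choose available elements one at a time, as long as one of them enlarges the set $S_1$ of subset sums by a factor $1+\log^{-14}n$. This stops within $\log^{18}n$ steps. Then $|(S_1+u)\setminus S_1|=o(|S_1|)$ for all $u\in\mathcal B$. Construct $S_2$ likewise, from further disjoint bundles.

Let $\mathcal B(r)$ be the Bohr set of radius $r$ of our $d$ characters, and put $\epsilon=\log^{-7}n$. By pigeonhole, some $r\le1/(10d)$ has $|\mathcal B(r)|\le2|\mathcal B(r-\epsilon)|$. Choose $s_i\in S_i$ with $s_i+u\in S_i$ for $99\%$ of $u\in\mathcal B(r)$. Then
$$s_1+s_2+\mathcal B(\epsilon)\subseteq S_1+S_2.\tag{3.2}$$

*Step 4: assembly.* Set the bundles according to $s_1+s_2$. Let $R_0$ consist of their uncovered vertices and a disjoint random *reservoir* of density $n^{-2c}$ in $\{v\in V(K):a(v)\le n^{4c-1}\}$, padded by vertices of small $b$-weight to be balanced. Every $v\in V'$ has $n^{1-7c}$ disjoint $v$-triples in the reservoir.

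Let $R$ consist of $R_0$ and the vertices of $K$ in the bundles. Let $\mathcal E$ contain the edges expressing $v-g(v)$ for $v\in R$, and those expressing the chosen elements $jg(e)$. Apply Lemma 3.2, avoiding the bundles and the $n^{1-c/4}/4$ vertices of greatest $b$-weight. Let $M_0$ consist of the edges of the bundles and a perfect matching of the absorber.

Now let $M$ and $\omega=\omega_0+t1_N$ be given. Take each edge of $N$ with probability $t$. Divide the $\omega_0$-weight of each surviving edge by its survival probability, and keep it with probability $n$ times this weight. The resulting $4$-graph has degrees $(1+O(n^{-0.4}))n$ and codegrees at most $\log^2n$. Apply Theorem C with $\delta=1/20$ to the functions $1$, $a(e)$ and $2a(e)+\theta_i(e)$. Their totals are concentrated because $a\le n^{-0.1}$ on $V''$.

We obtain a matching in $V''$ which misses at most $n^{1-90c}$ vertices, of $a$-weight at most $n^{-90c}$, and whose $\Theta$-sum is $\Theta(\omega)+O(n^{-90c})$. Cover the missed vertices using the reservoir. The uncovered set $L\subseteq R_0$ satisfies $\|\Theta(L)\|\le n^{-80c}$. Centering changed this sum by only $O(n^{-c/2})$, so $g(L)\in\mathcal B(\epsilon)$.

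Reset the bundles according to a representation of $s_1+s_2+g(L)$ in (3.2). For the new uncovered set $L'\subseteq R$, the sum $g(L')$ is a signed sum of chosen elements $jg(e)$. This also holds over $\mathbb Z$, as all entries are $o(n^2)$. Hence the absorber accepts $L'$. ∎

## 4. Exact labelings

Let $|S|=o(n)$ and $A=A(V\setminus S)$. A *solution* for $S$ is a matching $M$ covering $S$ with $f(V\setminus V(M))=0$. A *frame* on $S$ is a family of nonempty sets $L_v\subseteq A$ $(v\in S)$ such that
$$|L_u+L_v|\le|L_u|+|L_v|,\qquad-f(e\setminus\{v\})\in L_v\ \text{ whenever }e\cap S=\{v\}.$$
The *width* of $S'\subseteq S$ is $\operatorname{wd}(S')=\sum_{v\in S'}|L_v|/|A|$. When $S$ is enlarged, we pull back the sets $L_v$, and pull back $\{f(v)\}$ for each new vertex. Old widths are unchanged, and each new vertex has width $1/|A|$.

**Theorem 4.1.** *The set $S$ has a solution if it carries a frame satisfying one of the following conditions.*

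(a) $|S|\operatorname{wd}(S)^2=o(n)$.

(b) $S=S_a\cup S_b$, *where* $|S_a|^2=o(|A|)$ *and* $\operatorname{wd}(S_b)=o(1)$.

*Proof.* Fix $s\in A$. Divide the *left* side $(V_1\cup V_2)\setminus S$ into *blocks*
$$\{x\in V_1:f(x)=g\}\cup\{y\in V_2:f(y)=s-g\}\qquad(g\in A).$$
Divide the *right* side $(V_3\cup V_4)\setminus S$ similarly, using $-s$. A pair inside a block is *free*. Free pairs exist by (2.2). The link of a free pair consists of free pairs and pairs meeting $S$. So at most $2|S|$ blocks are unbalanced, and on each side we can fix $n-o(n)$ disjoint free pairs, to serve as *colors* for the other side.

It suffices to find on each side a perfect matching consisting of free pairs and of pairs lying in the link of an assigned color, with all the resulting edges disjoint. Indeed, if there are $k$ such edges, the uncovered vertices have sum $(n-k)s-(n-k)s=0$.

*Case 1: $\operatorname{wd}(S)|A|=o(n)$.* For each $v\in S$ and each block on its side, consider the $v$-triples consisting of a vertex of that block and a color. Only $o(n)$ of these families are nonempty. Apply (2.1), reserve the representatives, and discard the colors meeting them or $T$.

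In the link of a remaining color, every pair joining $S$ to a vertex outside $S\cup T$ can be replaced by its reserved counterpart, and the blocks can then be rematched. Apply Lemma 2.4 on each side, with the free and reserved pairs as $G_0$ and with colored pairs inside $S\cup T$. This finishes Case 1.

*Case 2: $\operatorname{wd}(S)|A|=\Omega(n)$.* Under (a) put $S_a=S$ and $S_b=\emptyset$; then $|S|\operatorname{wd}(S)=o(|A|)$. Under either hypothesis $|S|=o(|A|)$, and for a.e. $s$ only $o(|A|)$ pairs $u,v\in S_a$ have $\pm s\in L_u+L_v$. Take such an $s$. Let the *core* consist of the unbalanced blocks and the blocks joined to $S_b$ in the link of a color. It has $o(|A|)$ blocks.

For $x\in S\cap V_1$ and $y\in S\cap V_2$, a *bridge* consists of a non-core block and two different non-core colors $q,q'$, such that $\ell(q)$ joins $x$ to the block and $\ell(q')$ joins $y$ to it. Its two edges have the same effect on the sum as a colored pair $xy$. Define bridges on the right likewise.

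Only $o(|A|)$ pairs have bridges. Regard each bridge as a set of at most three blocks, and apply (2.1). Add $T$ to the core, reserve the representatives, and discard the colors in the core or in reserved blocks. By (2.2) the core has $o(n)$ vertices, and $n-o(n)$ colors remain. Every pair that still has a bridge has a reserved one.

On each side apply Lemma 2.4 to $S$ together with the core, taking the reserved bridges as $G_0$. We are done if both resulting graphs have perfect matchings. Suppose that the left graph $G$ has deficiency $m\ge1$.

The link of an unused color gives a perfect matching of $V(G)$, consisting of direct pairs and *detours* through non-core blocks. At least $m$ of these lead from $D_1$ to a vertex outside $N(D_1)$, and they must be detours. Two different colors cannot have such detours through the same block, since this would give a bridge leaving $D_1\cup N(D_1)$. Hence $m=1$, and almost all vertices lie in blocks of size two.

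The same argument applies to $D_2$. Thus all but $o(n)$ colors $q$ have a detour from some $x_q\in D_1$ to some $y_q\in D_2$, through a block $g_q$ of size two, and the $g_q$ are distinct. Denote its edges by $e_q\ni x_q$ and $e'_q\ni y_q$. After discarding $o(n)$ colors, these edges are disjoint, outside $S$, from all edges used in our two graphs.

The graph $G-x_q-y_{q'}$ has a perfect matching. Using it with $e_q$ and $e'_{q'}$, we make an error of $g_{q'}-g_q$ in the sum. If the right side is also deficient, there are $\Omega(n^3)$ choices for which the two errors cancel. Only $O(n^2)$ of them give intersecting edges, so we are done. Assume therefore that the right graph has a perfect matching.

Suppose that we can find a vertex $v\in S$ and sets $Q,Q'$ of colors as follows.

- $|Q|+|Q'|\ge1.1n$.
- For all $q\in Q$ and $q'\in Q'$, the above matchings can cover $v$ by one fixed colored pair or bridge.
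- There are $20$ disjoint unused $v$-triples outside $S$ with distinct $f$-sums.

Remove that pair or bridge. Cover its other end afresh if it lies in $S$, and cover $v$ so that the sum changes by some $g\ne0$. By (2.2) there are $\Omega(n)$ choices with $g_q-g_{q'}=g$, and one of them gives a solution.

If no vertex equals $x_q$ for more than $0.8n$ colors, then such a $v$ exists. Indeed, in an alternating tree spanning $D_1$, take a deepest vertex $v$ which equals $x_q$ for at least $20$ colors. Let $Q'$ contain all the colors. Let $Q$ contain those for which $x_q$ is outside the subtree of $v$; there are at least $0.2n-o(n)$ of them.

By symmetry we may thus assume that fixed vertices $x$ and $y$ equal $x_q$ and $y_q$ for $0.8n$ colors each. Repeat the whole construction with a second value of $s$, obtaining two such vertices on one of the sides. If one of them differs from $x$ and $y$, it serves as $v$ in the first construction. Otherwise, $\Omega(n)$ labels $g$ occur in detours from $x$ to $y$ for both values of $s$.

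For such a $g$, take the edge at $y$ from the first construction and the edge at $x$ from the second. This gives the right sum. The two colors are disjoint, since they are distinct members of $\ell(x'y)$, where $x'$ is the unique vertex of $V_1\setminus S$ with label $g$. All but $o(n)$ choices of $g$ avoid the other edges. ∎

**Lemma 4.1.** *Suppose that $S$ has a solution. Let $S_0\subseteq S$, $A_0=A(V\setminus S_0)$, and let $M$ be a matching inside $S$. Then $S$ has a solution $M'$ with*
$$|V(M')\setminus S|\le C\big(|S\setminus V(M)|+D\big),\qquad D=\min\{|A|,\ |S_0|+|A|/|A_0|\}.$$

*Proof.* Fix a solution. For $v\in S$ choose disjoint $v$-triples outside it, and extend $f$ to vanish on the resulting *default* edges. A matching covering $S$ is a solution exactly when its $f$-sum is $f(V)$.

Edges avoiding $S_0$ have sums in the kernel of $A\to A_0$. So a matching with no nonempty zero-sum part has at most $D$ edges. Delete a maximal zero-sum part from our solution. Add a maximal zero-sum set of edges of $M$ disjoint from what remains. Cover the rest of $S$ by default edges. ∎

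**Lemma 4.2.** *Let $\|\theta(e)\|\le a(e)$ on $V'$. Suppose that $\theta$ is flat on the large set $V''=\{v\in V':a(v)\le\eta\}$, where $\eta=o(1)$. Then its centered version on $V''$ extends to an exact labeling $\chi$ of $V'\setminus U$, for some $U\subseteq V'\setminus V''$ with the following properties. Either $U=\emptyset$ or $|A(V'\setminus U)|>|A(V')|$. Every frame on $V\setminus V'$ extends over $U$ with $\operatorname{wd}(U)\le Ca(V')/|A(V')|$.*

*Proof.* Let $\chi$ map the kernel of $A(V'')\to A(V')$ onto $\frac1N\mathbb Z/\mathbb Z$. Extend $\chi$ to each $v\in V'\setminus V''$ so that it vanishes on one edge through $v$ with three vertices in $V''$. For every edge $e$ in $V'$ we then have $\chi(e)\in\frac1N\mathbb Z$, and $\|\chi(e)\|\le C\max_{v\in e\setminus V''}a(v)$.

If $N=1$, take $U=\emptyset$. Otherwise put $U=\{v\in V'\setminus V'':Ca(v)\ge1/N\}$. For $v\in U$ let $L_v$ consist of the elements above $f(v)$ whose $\chi$-value lies within $Ca(v)$ of that of $v$. They make up a proportion at most $3Ca(v)$ of this coset. The inequality for $|L_u+L_v|$ holds because lengths of arcs add, and because the old sets are unions of such cosets. ∎

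From now on put $\eta=n^{20c-1}$ and $r=n^{1-16c}$.

**Theorem 4.2.** (i) *No frame with $|A|\ge n^{0.9}$ has finite width or satisfies* (b).

(ii) *There is a matching $M$ with $|V(M)|\le n^{0.1}$, which is a solution for $V(M)$, such that $|A(U)|\le Cn\eta$ whenever $U\cap V(M)=\emptyset$ and $|V\setminus U|\le r/2$.*

*Proof.* For (i) start with such a frame on $S^0$. For (ii) start with $S^0=\emptyset$. Given a frame on $S^j$, with group $A_j$, take a solution $M^j$ by Theorem 4.1 and Lemma 4.1, using $M=M^{j-1}$ (empty when $j=0$). Put $V'=V\setminus V(M^j)$. If $|A(V')|>|A_j|$, continue with $S^{j+1}=V(M^j)$.

Otherwise apply Theorem 3.1 to $V'$. Suppose that each $\theta_i$ is flat outside some set of at most $r$ vertices containing $\{a>\eta\}$. Increase $a$ by $2\eta$ on that set, so that $a(V')\le3n^{4c}$, and apply Lemma 4.2. If $U=\emptyset$ for every $i$, then Remarks 3.1 and 3.2 give a perfect matching. So some $U$ is nonempty, and we continue with $S^{j+1}=V(M^j)\cup U$.

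The group at least doubles at every step. Hence we eventually reach a $\theta_i$ which is flat outside no such set. Lemma 2.3 then gives the bound on $|A(U)|$ in (ii), which contradicts the starting assumption for (i). It remains to check that Theorem 4.1 applies throughout.

For (ii), each step adds $O(1)$ to the width, apart from $O(n^{4c})$ in total on account of the sets $U$. It adds $O(r)$ vertices while $|A_j|\le\sqrt n$. Afterwards use as $S_0$ the first $S^j$ with $|A_j|>\sqrt n$; each step then adds $O(r\log n)$ vertices. Thus (a) holds. At the end, $|V(M^j)|=O(n^{4c}|A_j|)\le n^{0.1}$.

For (i), use $S_0=S^0$. Each $U$ has size $O(n^{4c}|A_{j+1}|/|A_j|)\le n^{0.2}$, so each step adds $O(|S^0|+n^{0.2})$ vertices. The total added width is $O(|S^0|/|A_0|)+o(1)$. Hence (b) persists, and so does finiteness of the width. Since $|S^0|=O(|A_0|)$, there are $O(\log(n/(1+|S^0|)))$ steps. So the size stays $o(n)$. ∎

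## 5. Reduction to a labeling of finite energy

**Lemma 5.1.** *There is a matching $M_*$ such that Theorem 3.1, applied to $V'=V\setminus V(M_*)$, has the following outcome. The set $V^*=\{v\in V':a(v)\le n^{-0.1}\}$ misses at most $n^{0.21}$ vertices of $V$. In* (iii) *we may replace $\Theta$ by a labeling $(\theta,f):V'\to\mathbb T\times A$ such that:*

- *$f$ is exact, its differences generate $A$, $f(V')=0$, and $|A|\le Cn\eta$;*
- *$\theta$ has noise $O(n^{c-1})$ on $K$, and $|\theta(e)|\le a(e)$ on $V^*$;*
- *no $k\theta$ with $1\le k\le n^{0.95}$ is biased.*

*Proof.* Start with the matching of Theorem 4.2(ii). As long as deleting its vertices and at most $n^{0.2}$ others enlarges the group, do so, and find a new solution. Here we use Theorem 4.1(a) with $L_v=A$, and Lemma 4.1. We end with a solution $M_*$ of size $O(n^{0.2}\log n)$ such that deleting $n^{0.2}$ vertices does not change $A(V')$.

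Put $V^{**}=\{v\in V':a(v)\le\eta\}$. Suppose that all $\theta_i$ are flat on $V^{**}$. The sets $U$ of Lemma 4.2 then have size $O(n^{23c})$, so they are empty, and $H$ has a perfect matching. Thus $\theta_1$, say, is not flat on $V^{**}$.

For each $i$, some $k\theta_1+l\theta_i$ with $0<\max(|k|,|l|)\le n^{0.6}$ is biased. Otherwise consider the sum of $100\log n$ random differences of $(\theta_1,\theta_i)$ on $V_1\cap V^{**}$. Its nontrivial Fourier coefficients in this range are at most $n^{-10}$. Testing against a smooth bump, we see that it reaches every square of side $n^{-0.55}$ in $\mathbb T^2$. But these sums lie within $O(\eta\log n)$ of $D$, contrary to Lemma 2.2(ii).

By Remark 3.1 these combinations are exact. So the real vectors $\Theta(e)$, for $e\subseteq V^{**}$, are multiples of one primitive integer vector $\beta$. Split $\mathbb T^d$ as the product of the circle $\mathbb R\beta$ and a torus, and write $\Theta=(\theta,f)$. On $V^{**}$ the labeling $f$ is exact, with group of differences $A$, and $\theta$ is not flat. Lemma 2.3 gives $|A|\,\|\beta\|_\infty\le Cn\eta$, and Lemma 2.2(iii) gives the assertion on $k\theta$.

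By Remark 3.1, each $|A|(\beta_i\theta_j-\beta_j\theta_i)$ is exact on $V'$. Hence every edge with $\|\Theta(e)\|\le4n^{-0.1}$ has $f(e)=0$ and $|\theta(e)|\le\|\Theta(e)\|$. So $f$ is exact on $V^*$, on $K$, and on the edges in Theorem 3.1(ii). Since $A(V^*)=A(V')$, its restriction to $V^*$ extends to an exact labeling of $V'$. The edges just listed force this extension to equal $f$. Finally $f(V')=0$, because $M_*$ is a solution. ∎

Suppose that $\|F(e)\|\le a(e)$ on $V$, where $F=(\theta,f)$ takes values in $\Gamma=\mathbb T\times A$, $A$ is finite, and $a(V)=O(1)$. List the vertices $v_1,v_2,\dots$ by decreasing $a$. Choose an infinite $h\le\log n$ so small that $\sum_{j\le h}a(v_j)\approx\sum_{j\in\mathbb N}\operatorname{st}a(v_j)$. Call $v_1,\dots,v_h$ *heavy*.

For $j\in\mathbb N$ let $\mathcal L_j\subseteq\Gamma$ be the support of the distribution of $\operatorname{st}F(e)$ over the edges $e\ni v_j$. Put
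$$t=\operatorname{st}F(V),\qquad\mathcal T=\Big\{t-\sum_{j\in\mathbb N}b_j:\ b_j\in\mathcal L_j\Big\}.$$
Let $\Delta(e)=n\theta(e)$ if $e$ has no heavy vertex, and $\Delta(e)=0$ otherwise. The *cost* of a fractional perfect matching $\omega=O(n^{-2})$ of $H$ is $\operatorname{st}\sum\omega(e)\Delta(e)/n$. Let $\xi_-$ and $\xi_+$ be the infimum and supremum of the costs.

**Theorem 5.1.** *There is such a labeling $F$ with the following properties.*

(i) *For each $i$, the measure $\sum_{v\in V_i}\delta_{F(v)}$ can be transported to $n$ times the Haar probability measure of $\Gamma$ at total cost $O(1)$.*

(ii) *$\mathcal T$ misses the arc $(\xi_-,\xi_+)$ of $\mathbb T\times\{0\}$. If $\xi_-=\xi_+$, it misses some nonempty open arc with this endpoint.*

*Proof.* Take the objects of Lemma 5.1. Let $\theta^\circ=\theta-\psi$ be centered on $V^*$. Let $a^\circ$ be its greedy weights, and put $E=a^\circ(V^*)$. The edges of one sign in the greedy matching form a matching $N$ with $|\theta^\circ(N)|\ge E/8$. By the choice of $b$, we can make $M_0$ and $R_0$ avoid any given finite set and have negligible weight for finitely many given weight functions. We do so without further mention.

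*Step 1: tuning.* Let $\omega$ be a weighting of $H[V^*]$ with degrees $1+o(1)$ and $\epsilon\le n^2\omega\le1/\epsilon$, where $\epsilon>0$ is standard. Let $V''\subseteq V^*$ be large and balanced, with $a^\circ(V^*\setminus V'')=o(E)$. We claim that the values of $\theta^\circ$ on admissible fractional perfect matchings of $V''$ include an interval whose ends are, up to $o(E)$,
$$\theta^\circ(\omega)\quad\text{and}\quad\theta^\circ(\omega)+\epsilon\,\theta^\circ(N)/24.\tag{5.1}$$
Add weight $t'\in[0,\epsilon/24]$ to the edges of $N$ inside $V''$, and restore the degrees by Lemma 2.1. The restoration does not affect the value, since $\theta^\circ$ is centered. Now restrict to $V''$ and correct the degrees, which are $1+o(1)$, by Lemma 2.1. This changes the value by $o(E)$. The claim follows by convexity.

If $E$ is infinite, extend $M_*\cup M_0$, using vertices of small weight, to cover $V\setminus(V^*\cup R_0)$. The $f$-sum is right, and (5.1) covers the circle, so $H$ has a perfect matching. Hence $E=O(1)$.

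Suppose that $E/|A|=o(1)$. Choose $\eta_1$ with $E=o(n\eta_1)$ and $n\eta_1=o(|A|)$. By Lemma 2.3, $\theta^\circ$ is flat on $\{a^\circ\le\eta_1\}$. Apply Lemma 4.2 to the frame with $L_v=A(V^*)$ on $V\setminus V^*$. If the new group has order $k<n^{0.9}$, then $k\theta$ is biased, as $\sum_v\|\theta(v)-\chi(v)\|=O(n^{3c})$ on $\{a^\circ\le\eta_1\}$. So $k\ge n^{0.9}$, and the new frame satisfies (b), contrary to Theorem 4.2(i). Thus $A$ is finite and $E=\Omega(1)$.

*Step 2: labeling all vertices.* On $K[V^*]$ we have $|\psi(e)|\le Cn^{c-1}+a^\circ(e)$. By Lemma 2.1, $\psi$ is there the sum of a function that is $O(n^{c-1})$, a function of finite $\ell^1$-norm, and constants $O(n^{3c-1})$ on the parts which add up to zero. Putting $\psi=0$ outside $V^*$, we may therefore assume that $\psi(R_0)=o(1)$.

Let $F=(\theta-\psi,f)$ on $V^*\cup V(K)$. For any other $v$, consider the sums of its triples, take a most popular arc of length $1/\log n$, and let $-F(v)$ be the median in that arc. Every $v\notin V^*$ now has *neutral* edges: their other vertices lie in $V^*$ and have weight at most $n^{-1/2}$, and $\|F(e)\|\le1/\log n$. They can be chosen of either sign, up to an error $n^{-1/2}$, and outside any prescribed set of size $O(n^{1-c/2})$.

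By Step 1, it would suffice to cover $V\setminus(V^*\cup R_0)$ by a matching $M\supseteq M_0$ of size $o(n)$ and $a^\circ$-weight $o(1)$, avoiding $R_0$, such that $\operatorname{st}(F(V)-F(M))$ lies strictly inside the arc (5.1).

*Step 3: passing to a quotient.* Let $\Gamma_0$ be the closed subgroup generated by the elements which equal $\operatorname{st}F(e)$ for infinitely many disjoint edges $e$. A closed subsemigroup of a compact group is a group. So we can reserve finitely many such edges, of infinitesimal weight, whose subset sums are as dense in $\Gamma_0$ as we please. Using them or neutral edges adjusts $F(M)$ accordingly.

By compactness, for each standard $\epsilon>0$ some finite set meets all edges whose norm modulo $\Gamma_0$ is at least $\epsilon$. In particular, Theorem 4.1 supplies a finite matching which makes the sum right in the component group of $\Gamma/\Gamma_0$. If $\Gamma_0\supseteq\mathbb T$, this gives a perfect matching. Hence $\Gamma_0$ is finite, and $\Gamma/\Gamma_0$ is again a circle times a finite group.

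Suppose that $F$ has infinite energy modulo $\Gamma_0$. Since $E=O(1)$, there is then a matching of edges meeting $V\setminus V^*$, of $a^\circ$-weight $o(1)$, whose values lie in the circle, are arbitrarily small, have one sign, and add up to more than $2$ in absolute value. Substitute them one at a time for neutral edges of the opposite sign. The sum goes around the circle in small steps, and again we obtain a perfect matching.

So the energy is finite. We now replace $\Gamma$ and $F$ by their quotients, and let $a$ witness the energy.

*Step 4: proof of* (ii). Let $b_j\in\mathcal L_j$. Let $\omega$ be a fractional perfect matching of $H$ with $\epsilon\le n^2\omega\le1/\epsilon$. Cover the remaining heavy vertices by disjoint edges, through other vertices of tiny weight, whose total is as close as we please to $\sum b_j$.

Cover each remaining $v\notin V^*$ in turn. Choose its edge with probability proportional to $\omega$, among those whose other vertices are unused, lie in $V^*$ and have weights at most $n^{-1/2}$. This conditioning changes the distribution by $o(1)$, and $\sum a(v)^2=o(1)$ over non-heavy vertices. So these edges contribute, up to $o(1)$, the part of the cost of $\omega$ coming from edges outside $H[V^*]$.

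By Steps 1–3, $t-\sum b_j$ avoids an open arc which starts at the cost of $\omega$, has a fixed direction, and has length $\Omega(\epsilon)$. Varying $\omega$ gives (ii).

*Step 5: proof of* (i). Suppose that $\theta$ is flat on $\{a\le k/n\}$ for all sufficiently large finite $k$. Then it is so for some infinite $k\le\log n$. Lemma 4.2, with $V'=V$, gives a frame of finite width. As in Step 1 its group has order at least $n^{0.9}$, contrary to Theorem 4.2(i).

So Lemma 2.3 applies for some finite $k$. Every $g\in\Gamma$ is within $O(1/n)$ of some $F(v)-F(v')$, where $v,v'$ lie in any prescribed part and have weight at most $k/n$. Comparing two links as in Lemma 2.2 gives a permutation $\iota$ of $V_i$ with $\sum_u\|F(\iota u)-F(u)-g\|=O(1)$. Average over $g$. ∎

## 6. A criterion for perfect matchings

In this section $p\in V_1\times V_2$ and $q\in V_3\times V_4$. Let $B$ be the $n$-regular bipartite graph joining $p$ to the members of $\ell(p)$. For sets $P,Q$ of pairs put
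$$\kappa(P,Q)=\max_u\ \sum_{pq\in B[P,Q]}(u_p+u_q)^2\Big/\sum u^2.$$
A link *respects* a set of vertices if that set is a union of its pairs.

**Lemma 6.1.** *Let $|P|+|Q|=O(n)$ and $\kappa(P,Q)\ge(1+\Omega(1))n$. Suppose that $V_1\cup V_2$ and $V_3\cup V_4$ are partitioned into blocks, and that all but $o(n)$ vertices lie in blocks of size at most a finite $k$. Suppose that each block is respected by the links of all but $o(n)$ members of $Q$ or $P$, respectively. Then $H$ has a perfect matching.*

*Proof.* A maximizing vector $u\ge0$ satisfies $\sum_q(u_p+u_q)=\kappa u_p$. Hence its entries are $O(\sum u/n)$, and deleting a sufficiently small multiple of $n^2$ edges preserves the hypothesis on $\kappa$.

Delete pairs of small degree repeatedly, and split along cuts with $o(n^2)$ edges, discarding $o(n)$ pairs. One of the finitely many pieces retains the hypothesis. Thus we may assume that $B[P,Q]$ has minimum degree $\Omega(n)$, and that any two of its vertices are joined by $\Omega(n^{l-1})$ paths of some length $l\le C$. The new maximizing vector then has all its entries of the same order.

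Let $\lambda(pq)=u_p+u_q$ on $B[P,Q]$, scaled to have total $1$, and let $\lambda=0$ elsewhere. Its marginals are $\lambda(p)=\kappa u_p$ and $\lambda(q)=\kappa u_q$. Averaging (1.1) over $\lambda$ gives the weighting
$$\omega(pq)=\lambda(p)+\lambda(q)-n\lambda(pq).$$
It is nonnegative, and is of order $1/n$ on every edge of $B$ meeting $P\cup Q$. Its marginals are $m(p)=\sum_{q\in\ell(p)}\lambda(q)$ and $m(q)=\sum_{p\in\ell(q)}\lambda(p)$.

Only $O(n)$ pairs lie inside blocks of size at most $k$. By pigeonhole there is an infinitesimal $\delta\ge1/\log n$ such that those with $m<\delta$ have total $m$-mass $o(\delta n)$, and such that the errors in the hypothesis are $o(\delta n)$.

For each block of size at most $k$, independently choose a pair on the other side according to $\lambda$, and use its link on the block. Call the block *lost* if this link does not respect it, or uses in it a pair with $m<\delta$. Larger blocks are also lost.

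Give an edge of $B$ between selected pairs the weight $\omega(pq)/(m(p)m(q))$. Each pair is selected with probability at most its $m$-value, and the total shortfall is $o(\delta n)$. By the bounded differences inequality we may assume the following.

- The lost blocks have $o(\delta n)$ vertices.
- All weighted degrees are at most $1+o(\delta)$, and the total weight is $n-o(\delta n)$.
- Each selected pair has $\Omega(\delta n)$ selected neighbors in $P\cup Q$.
- The selected members of $P\cup Q$ retain the above degree and path properties.

By Lemma 2.4, cover each lost block in turn by edges whose other halves are distinct selected members of $P\cup Q$. The remaining selected pairs form a balanced bipartite graph with the last three properties.

Suppose that $|N(S)|<|S|$ in this graph. Then the weight leaving $S\cup N(S)$ is $o(\delta n)$, so only $o(\delta n^2)$ edges of $B[P,Q]$ leave it. By the path property, one side of this cut has $o(\delta n)$ members of $P\cup Q$. But each side contains a vertex together with all its neighbors, a contradiction. Hall's theorem completes the matching. ∎

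## 7. Proof of Theorem 1.1

Take $F$ from Theorem 5.1 and put $\rho=\xi_+-\xi_-$. Write edges as $e=p\cup q$ as in Section 6. Everything below applies to each of the three splittings of the parts into two pairs. A bar with subscript $p$ denotes the average over the edges containing $p$.

*Step 1: the identity and duality.* Apply $F$ to (1.1). For a.e. $e$, each heavy vertex lies in exactly one edge of the two links, and that edge has no other heavy vertex. Let $b_j(e)\in\mathcal L_j$ be its value at $v_j$. Then
$$t-\sum_jb_j(e)=(J(e),0),\qquad J(e)=\operatorname{st}(\bar\Delta_p+\bar\Delta_q-\Delta(e)).\tag{7.1}$$
Thus $J\notin(\xi_-,\xi_+)$ a.e.

By linear programming duality, the least cost subject to $\omega\le kn^{-2}$ is the maximum of $\mathbb Eu(e)-k\,\mathbb E(\Delta(e)-u(e))^-$ over $u:V\to\mathbb R$. Take $k$ infinite but so small that this cost is $\approx\xi_-$. We obtain $u$ such that $Y(e)=\Delta(e)-u(e)$ satisfies $\mathbb EY^-\approx0$ and $\mathbb Eu(e)\approx\xi_-$. By Lemma 2.1 we may assume that $\|u\|_1=O(n)$. Similarly we obtain $Y'=u'-\Delta$ for $\xi_+$.

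Put $\phi_p=\operatorname{st}\bar Y_p$ and $\phi'_p=\operatorname{st}\bar Y'_p$. In a.e. statements we identify $Y$ and $Y'$ with their standard parts. Then $Y,Y'\ge0$, $\mathbb E[Y\mid p]\le\phi_p$, and
$$J=\xi_-+\phi_p+\phi_q-Y=\xi_+-\phi'_p-\phi'_q+Y'.\tag{7.2}$$

Call $\gamma(v)=F(v)-(u(v)/n,0)$ the *position* of $v$. Theorem 5.1(i) holds for $\gamma$ too. Divide $\Gamma$ into *cells* of length $1/n$. Spreading a large number $k$ of points from one cell costs $\Omega(k^2/n)$. Hence
$$\sum_{\text{cells}}(\text{number of vertices in the cell})^2=O(n).\tag{7.3}$$

*Step 2: links on which $Y$ vanishes.* Let $P_0=\{p:\phi_p=0\}$ and $Q_0=\{q:\phi_q=0\}$ have measures $\alpha$ and $\beta$. Put $\mathcal Z=B[P_0,Q_0]$. We claim:

(7.4) $\mathbb P(\mathcal Z)\le(\alpha+\beta)/4$, with equality only if a.e. member of $P_0\cup Q_0$ has half of its edges in $\mathcal Z$.

Suppose not. Consider the quotient $\mathbb E[(g_p+g_q)^21_{\mathcal Z}]/(\mathbb Eg_p^2+\mathbb Eg_q^2)$ for functions $g$ on $P_0\cup Q_0$. At $g=1$ it either exceeds $1$, or equals $1$ without being stationary. So it exceeds $1$ for some bounded $g$. Discard the pairs whose degree in $\mathcal Z$ has measure zero.

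On $\mathcal Z$ we have $J=\xi_-$, an endpoint of the forbidden arc. So each $b_j(e)$ is an endpoint of an arc of fixed length that misses $\mathcal L_j$. Consequently $b_j$ takes only finitely many values on $\mathcal Z$.

Up to null sets we may take $P_0,Q_0$ internal, with $\overline{|Y|}\le\delta$ on all their links, for an infinitesimal $\delta\ge1/\log n$. Divide $\Gamma$, with a random shift, into windows of length $\delta^{1/4}/n$. For a.e. edge of $\mathcal Z$, the points $\gamma(p)$ and $-\gamma(q)$ share a window. So some window, containing a point $s$, gives sets $P,Q$ with $\kappa(P,Q)\ge(1+\Omega(1))n$. By (7.3), $|P|+|Q|=O(n)$.

Place $x\in V_1$ at $\gamma(x)$ and $y\in V_2$ at $s-\gamma(y)$. For $q\in Q$, the non-heavy pairs of $\ell(q)$ have total length at most $2\delta^{1/4}$. By overspill, having discarded another null set before choosing the window, we can arrange the following for some infinite $h'\le h$.

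- The partners of the $v_j$ with $j\le h'$ lie in at most $\delta^{-1/16}$ fixed arcs of total length $o(1)$.
- For $h'<j\le h$, the partner of $v_j$ lies in one fixed arc of length $2a(v_j)+n^{-1/3}$. These lengths also add up to $o(1)$.

Cut $\Gamma$ at every cell boundary which lies outside these arcs and is crossed by non-heavy pairs in at most $\delta^{1/8}n$ of the links. All but $o(n)$ boundaries qualify. The segments define blocks. Merge those containing arcs of the first kind, and add each heavy vertex to the block of its partners. Every block is respected by all but $o(n)$ links, and almost all vertices lie in blocks that are single cells. Do the same for $V_3\cup V_4$.

It remains to bound these cells. Suppose that a positive proportion of $V_2$ lies in cells with at least $k$ vertices. For a.e. such cell and a.e. $q\in Q_0$, the link $\ell(q)$ sends $k$ of its vertices into three consecutive cells of $V_1$, at a location which varies with $\gamma(q)$ by translation. By (7.3) these locations range over $\Omega(n)$ cells, with a constant independent of $k$. Thus $k\le C$. The other parts are treated alike. Lemma 6.1 now gives a perfect matching, and this proves (7.4).

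*Step 3: Markov's inequality.* If $\rho=0$, then $\phi=0$ a.e., contrary to (7.4). So $\rho>0$. Let $\mathcal C=\{J\le\xi_-\}=\{Y\ge\phi_p+\phi_q\}$. On $\mathcal C\setminus\mathcal Z$ both $\phi_p$ and $\phi_q$ are positive, and
$$1\le\frac Y{\phi_p+\phi_q}\le\frac14\Big(\frac Y{\phi_p}+\frac Y{\phi_q}\Big).$$
Hence $\mathbb P(\mathcal C)\le\mathbb P(\mathcal Z)+(2-\alpha-\beta)/4\le\frac12$. Likewise $\mathbb P(J\ge\xi_+)\le\frac12$. By Step 1, equality holds throughout.

In particular $\mathbb E[Y\mid p]=\phi_p$, so null sets contribute only $o(1)$ to the internal average of $|Y|$ on a.e. link. Put $\tau=1$ on $\mathcal C$ and $\tau=-1$ elsewhere, and let $W=Y+Y'$. Then $\mathbb E[\tau\mid p]=\mathbb E[\tau\mid q]=0$, and a.e.
$$\begin{aligned}\tau=1:&\quad Y'=0,\quad W=2\phi_p=2\phi_q,\quad\phi'_p+\phi'_q=\rho;\\\tau=-1:&\quad Y=0,\quad W=2\phi'_p=2\phi'_q,\quad\phi_p+\phi_q=\rho.\end{aligned}\tag{7.5}$$
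It follows that $0\le W\le2\rho$, and that the distribution of $W$ is symmetric about $\rho$. The remaining steps rule out this extremal structure.

*Step 4: two possible shapes.* Write $W=\rho+W_1(x)+W_2(y)+W_3(z)+W_4(w)$, where each $W_i$ has mean zero. Put $\delta_p=\phi_p-\phi'_p$. By (7.5),
$$\tau(W_3+W_4)=\delta_p,\qquad\tau(W_1+W_2)=\delta_q.\tag{7.6}$$
Thus $(W_3+W_4)^2$ is a function of $p$, and so is independent of $z$. Taking its mean given $z$, and using symmetry, we see that each $|W_i|$ is a constant $c_i$.

The signs $\tau,\tau',\tau''$ belonging to the splittings $12|34$, $13|24$, $14|23$ agree wherever $W>0$. Suppose first that each $W_i$ is constant on $\{W=0\}$. Then $\mathbb E[(\tau-\tau')W_3\mid x]=0$. Also $\mathbb E[\tau'W_3\mid x]=0$. With the analogous facts for $W_4$, this gives $\mathbb E[\delta_p\mid x]=0$. Any three vertices of a random edge are independent, so the three functions $\tau(W-\rho)=\delta_p+\delta_q$ are orthogonal. Therefore
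$$3\operatorname{Var}W=\mathbb E[(\tau+\tau'+\tau'')^2(W-\rho)^2]\ge\tfrac92\operatorname{Var}W.$$
So $W=\rho$, and we have the first shape.

(A) On a.e. link, $Y=0$ on half of the edges and $Y=\rho$ on the other half.

Otherwise the $W_i$ are almost never all nonpositive, since that pattern would be the unique minimizer of $W$. Any three of them are independent. Hence all $c_i>0$, and the number of negative signs is odd. Order the parts so that $c_1\ge\dots\ge c_4$. Since two patterns have $W=0$, we get $c_3=c_4$ and $\rho=c_1+c_2$.

So $W>0$ on edges with one negative vertex. On these edges, (7.6) shows that $\tau$ is determined by the negative vertex together with any one other vertex. By independence it is determined by the negative vertex alone. Call that vertex *active* if $\tau=1$.

The mean of $\tau$ vanishes on the link of any two positive vertices. So half of the negative vertices in each part are active. Since $Y$ has only one nonzero value on such a link, all $c_i$ are equal. This is the second shape.

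(B) $Y=2\rho$ on the edges with three positive vertices and one active vertex, and $Y=0$ elsewhere.

In case (B), $\phi_p=\rho$ if $p$ consists of two positive vertices, or of a positive and an active vertex. For other pairs $\phi_p=0$.

*Step 5: the heavy vertices.* By (7.1) and (7.5), the sum of the $b_j(e)$ on either side has a distribution invariant under translation by $\rho$. In the definition of $\mathcal T$ the two sides may be chosen independently. So $\mathcal T\supseteq\xi_-+\mathbb Z\rho$, even with the $b_j$ on one side held at typical values. Theorem 5.1(ii) now shows that $\rho=1/m$ for an integer $m$. It also shows that two elements of one $\mathcal L_j$ on the same circle differ by a multiple of $\rho$.

We claim that $m|A|\le2$. Measure positions in units of $1/n$, ignoring infinitesimals.

In case (A), pass from a pair along a random edge of $B$ with $Y=0$, and back along one with $Y=\rho$. This preserves the uniform measure and raises the sum of the pair by $\rho$. Apply it to two different pairs of a random $x$-triple in succession, and complete the new triple to an edge. The new vertex lies $\rho$ or $2\rho$ below $x$.

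In case (B), start at a positive pair. Pass in $B$ to a pair with an active vertex, then to a negative pair, then to a pair with an inactive negative vertex, and then to a positive pair. This lowers the sum by $2\rho$. Apply it to $xy$ in an edge $xyzw$ in which only $w$ is negative, and keep $w$. We obtain a positive vertex $2\rho$ above $z$.

All these distributions have bounded density, so the steps can be iterated. Thus a positive proportion of a part lies in arbitrarily long chains of distinct points with gaps at most $2\rho$. By Theorem 5.1(i) and (7.3), the local density of a part tends in probability to $1/|A|$ as the window grows. This proves the claim.

Next, there is a homomorphism $\pi:\Gamma\to\mathbb T$, equal to multiplication by $m$ on $\mathbb T$, which is constant on $\mathcal L_j$ for all $v_j$ in some three parts. This is clear if $|A|=1$. Let $|A|=2$, so that $m=1$. Call $v_j$ *flexible* if $\mathcal L_j$ has two elements, and let $g_j$ be their difference.

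Two parts cannot contain exactly one flexible vertex between them. Say that this vertex is $x\in V_1$ and the other part is $V_2$. Summing $f$ over $\ell(zw)$ shows that $f(y)+(n+1)(f(z)+f(w))$ is a.e. constant on the edges through $x$. This contradicts the equidistribution of $f$ if $n$ is odd, and flexibility if $n$ is even.

So either all flexible vertices lie in one part, or there are at least three of them. In the latter case, $\mathcal T\cap\mathbb T=\{\xi_-\}$ forces $g_i\pm g_j=0$ for any two, as a third can correct the $A$-component. Thus the $g_j$ all equal one element of order two, and we let $\pi$ be the corresponding quotient map.

*Step 6: counting crossings.* Replace the positions by $\gamma(v)=n\pi(F(v))-mu(v)\in\mathbb R/n\mathbb Z$. For heavy vertices in our three parts use instead $n\pi(F(v_j)-b_j)$, with $b_j=0$ for infinite $j$. Call any two of these three parts $V_3$ and $V_4$. On a.e. link $\ell(p)$ we have $\gamma(e)=mY(e)$, with total error $o(n)$.

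Summing over the link shows that $\gamma(p)-m\phi_p$ is a.e. constant modulo $1$, up to an infinitesimal. In both cases $m\phi_p$ is constant modulo $1$. Varying the two parts, we see that $\gamma$ is a.e. constant modulo $1$ on every part. Shift the parts by constants with sum zero, and round. We may thus assume that $\gamma$ takes values in $\mathbb Z/n\mathbb Z$. Let $\mu_i(k)$ count the vertices of $V_i$ at $k$. The transport bound and (7.3) persist.

Represent $zw\in\ell(p)$ by the short signed arc from $-\gamma(p)-\gamma(w)$ to $\gamma(z)$. Let $\Phi_p(k)$ be the signed number of arcs covering $(k-1,k)$. Its mean is $\approx m\phi_p$, and
$$\Phi_p(k)-\Phi_p(k+1)=\mu_3(k)-\mu_4(-\gamma(p)-k).$$
Let $D_i$ have mean zero and satisfy $D_i(k)-D_i(k+1)=\mu_i(k)-1$. Then
$$\Phi_p(k)\approx m\phi_p+D_3(k)+D_4(1-\gamma(p)-k).\tag{7.7}$$
Arcs which disagree with (A) or (B) have total length $o(n)$, so they can be ignored at a.e. $k$.

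In case (A), let $n\nu(s)$ count the pairs $p$ with $\gamma(p)=s$. The move in Step 5 shows that $\sum_s|\nu(s+1)-\nu(s)|=o(n)$. With the transport bound this gives $\nu\approx1$ a.e. Now count in two ways the edges with $Y=\rho$, $\gamma(z)=k$ and $\gamma(w)=l$. For a.e. $(k,l)$ we obtain
$$\mu_3(k)\mu_4(l)\approx2\big(\tfrac12+D_3(k)+D_4(l)\big),$$
where the bracket is infinitely close to an integer by (7.7). A product which is a sum of functions of the separate variables has a constant factor. That factor equals its mean $1$, and the other factor is even. So exactly one of $\mu_3,\mu_4$ equals $1$ a.e. This cannot hold for all pairs among three parts.

In case (B), a.e. $p$ with $\phi_p=\rho$ has the same sum as a typical $p'$ with $\phi_{p'}=0$. Indeed, follow an edge with $\tau=-1$ and then one with $\tau=1$; both have $Y=0$ by (7.5). Since $\Phi_{p'}=0$ a.e., (7.7) gives $\Phi_p=1$ a.e.

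First let $p$ consist of a positive and an active vertex. Then $\Phi_p=1$ says that the arcs $(\gamma(z)-2,\gamma(z))$ of the positive $z\in V_3$ cover a.e. unit interval. Now let $p$ be a positive pair. Its link contains the arcs $(\gamma(z')-2,\gamma(z'))$ of almost all active $z'\in V_3$, and by (7.3) these cover a set of positive measure. It also contains the arc of a typical positive $z$ with probability $\frac12$, namely when the partner of $z$ is active. Hence $\Phi_p\ge2$ with positive probability, a contradiction.

Both shapes are impossible. So $H$ has a perfect matching, and Theorem 1.1 is proved. ∎
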